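\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\def\bc{{\mathbb{C}}}
\def\bp{{\mathbb{P}}}
\def\mm{{\mathfrak{m}}}
\def\O{{\mathcal{O}}}
\def\ga{{\gamma}}
\def\la{{\lambda}}
\def\eps{{\varepsilon}}

\begin{document}
\title{Isolated zeros of holomorphic flows on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{Section:intro}

Let $X$ be an irreducible complex algebraic variety of positive dimension,
possibly singular, and let $\eta$ be a holomorphic vector field on $X$. We
assume throughout that $\eta$ is of \emph{algebraic type}: every point has a
Zariski open neighborhood on which $\eta=g\xi$, where $\xi$ is an algebraic
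vector field and $g$ is a holomorphic function without zeros. Polynomial
vector fields on $\bc^n$ are the main example. Denote by $\ga_x$ the local
solution of $\eta$ with $\ga_x(0)=x$. We say that $\eta$ \emph{has meromorphic
solutions} if $f\circ\ga_x$ extends meromorphically to $\bc$ for every $x\in X$
and every rational function $f$ regular at $x$. This is the case when $\eta$ is
\emph{complete}, i.e.\ generates a holomorphic action of $\bc$, which in general
is transcendental. It is also the case for the classical systems solved by
elliptic or Painlev\'e functions. A zero $p$ of $\eta$ is \emph{nilpotent} if
$\eta$ induces a nilpotent map, possibly zero, on $\mm/\mm^2$, where $\mm$ is
the maximal ideal of the local ring at $p$. A \emph{separatrix} is a germ of
invariant analytic curve through $p$.

In dimension two, the existence of a flow puts strong restrictions on a singular
point. Following Orlik and Wagreich \cite{OW}, Camacho, Movasati and Sc\'ardua
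\cite{CMS} showed that a normal Stein surface with a dicritical $\bc^*$-action is
affine and quasi-homogeneous. Guillot \cite{Guillot} showed that a singular point
of a Stein surface which is an isolated zero of a complete vector field is
quasi-homogeneous or a cyclic quotient. Rebelo \cite{Rebelo} proved that the
second jet of a complete vector field on a smooth surface never vanishes at an
isolated zero. That the same holds in every dimension, even for semicomplete
germs, is a well-known conjecture of Ghys (see \cite{Rebelo,GR,RR}).

The two-dimensional proofs use the resolution of foliations and the index and
separatrix theorems of Camacho and Sad \cite{CS}. From dimension three on,
separatrices need not exist \cite{GL}, and the partial results in dimension three
again go through resolution \cite{RR}. As far as we know, the conjecture was open
even for complete polynomial vector fields on $\bc^n$. We show here that a flow
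of algebraic type produces the missing separatrix, in every dimension.

\begin{Theorem}
\label{Theorem:main}
Let $\eta$ be a vector field of algebraic type with meromorphic solutions on $X$,
and let $p$ be a nilpotent zero of $\eta$. Then $p$ lies on an irreducible
invariant algebraic curve $C$ such that either
\begin{enumerate}
\item $\eta$ vanishes identically on $C$, or
\item $C$ is parametrized by a non-constant solution $\ga$ of $\eta$ which is a
rational function of $t$ and satisfies $\lim_{t\to\infty}\ga(t)=p$.
\end{enumerate}
\end{Theorem}

No assumption is made on the first non-zero jet of $\eta$ or on the singularities
of $X$. At an isolated zero only the second alternative can occur. This gives
Ghys' conjecture and the separatrix theorem for these vector fields.

\begin{Corollary}
\label{Corollary:ghys}
Let $\eta$ be of algebraic type with meromorphic solutions, and let $p$ be an
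isolated zero. Then the second jet of $\eta$ at $p$ is not zero, i.e.\
$\eta(\mm)\not\subset\mm^3$. If $X$ is smooth at $p$, then $\eta$ has a separatrix
through $p$.
\end{Corollary}

On Stein varieties the conclusion is stronger. An isolated zero of a flow can only
occur at a point that carries, at least formally, an action of $\bc^*$.

\begin{Theorem}
\label{Theorem:stein}
Suppose that $X$ is Stein, for instance affine, and that $\eta$ is complete and of
algebraic type. Then the linear part of $\eta$ at any isolated zero $p$ has a
non-zero eigenvalue. Moreover, the completed local ring $\widehat\O_{X,p}$ admits a
non-trivial $\bc^*$-action commuting with $\eta$.
\end{Theorem}

In particular, a complete polynomial vector field on $\bc^n$ vanishes along a curve
through each of its nilpotent zeros. When the flow is an algebraic action of the
additive group, this is the theorem of Bia{\l}ynicki-Birula \cite{BB} that such an
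action has no isolated fixed point. Our results do not settle Ghys' conjecture for
arbitrary semicomplete germs, nor Theorem~\ref{Theorem:stein} for vector fields that
are not of algebraic type; see Remark~\ref{Remark:limits}.

The proof of Theorem~\ref{Theorem:main} is an induction on the dimension, and the
foliation is never resolved. In \S\ref{Section:growth} we study the Nevanlinna
characteristic of $\ga_x$ as a function of $x$. In \S\ref{Section:psh} we use it to
construct a plurisubharmonic function of logarithmic growth which is constant along
the orbits and has a pole at every nilpotent zero. In \S\ref{Section:subvarieties}
we prove that such a pole cannot be isolated, and obtain a smaller invariant
subvariety through $p$. Curves are treated in \S\ref{Section:curves}, and the proofs
are completed in \S\ref{Section:proofs}. The plurisubharmonic dependence of growth
on parameters goes back to Lelong (see \cite{LG}), and related potential theory was
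applied to flows and foliations by Suzuki \cite{Suzuki} and Brunella
\cite{Brunella}. The idea of finding algebraic subvarieties from the Lelong numbers
of a limit current is due to Bombieri \cite{Bombieri}.

\section{Growth of the solutions}
\label{Section:growth}

\subsection{The setting}
Theorem~\ref{Theorem:main} concerns a Zariski neighborhood of $p$, and its hypotheses
pass to Zariski open subsets. Until the end of \S\ref{Section:curves} we may
therefore assume that $X$ is a closed irreducible subvariety of $\bc^N$, of dimension
$n$, and that $\eta=g\xi$ on $X$ has meromorphic solutions. We extend $\xi$ to a
polynomial vector field on $\bc^N$ of degree at most $k$, with $k\geq1$, and $g$ to an
entire function. The local flow $\phi_s$ of the extended field $\eta$ preserves $X$,
its regular part $X^*$, and each irreducible component of its singular set.

Let $Y\subset\bp^N$ be the closure of $X$. Let $\pi\colon\tilde Y\to Y$ be a
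resolution of singularities which is an isomorphism over the regular part, and put
$\tilde X=\pi^{-1}(X)$. We regard $X^*$ as a subset of $\tilde X$. For $x\in\tilde X$
we write $|x|$, $g(x)$, $\ga_x$ for the corresponding objects at $\pi(x)$. The vector
field does not need to lift to $\tilde X$. We denote by $\omega$ the Fubini--Study
form, with potential $\frac12\log(1+|x|^2)$ and area one on lines.

\subsection{The characteristic function}
We use the following theorem of Rothstein \cite{Rothstein}. Let $U$ be a polydisc and
let $f$ be holomorphic on $\{|t|<\delta\}\times U$. If $f(\cdot,x)$ extends
meromorphically to $\bc$ for each $x\in U$, then $f$ extends meromorphically to
$\bc\times U$.

It follows that, on a small coordinate polydisc $U\subset\tilde X$, the coordinates of
$\ga_x(t)$ are meromorphic functions of $(t,x)\in\bc\times U$. Since $\bc\times U$ is
Stein and contractible, we can write them as $F_j/F_0$, where
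$$
F=(F_0,\ldots,F_N)\colon\bc\times U\to\bc^{N+1}
$$
is holomorphic and its zero set has codimension at least two. This reduced
representation is unique up to a holomorphic factor without zeros. On an open set where
all the $F_j/F_0$ are holomorphic, $F_0$ has no zeros. In particular $F_0(0,x)\neq0$.
For $r>0$ define
$$
m(r,x)=\frac1{2\pi}\int_0^{2\pi}\log|F(re^{i\theta},x)|\,d\theta-\log|F_0(0,x)|,
$$
and let $\mu_x=\frac1{2\pi}\Delta_t\log|F(t,x)|$, a positive measure on $\bc$. Neither
depends on the choice of $F$, so both are defined for all $x\in\tilde X$. Jensen's
formula reads
\begin{equation}
\label{eq:jensen}
m(r,x)=\tfrac12\log(1+|x|^2)+\int_\bc\log^+\frac r{|t|}\,d\mu_x(t).
\end{equation}
In particular $m\geq0$.

\begin{Lemma}
\label{Lemma:char}
The function $m$ and the measures $\mu_x$ have the following properties.
\begin{enumerate}
\item $(\zeta,x)\mapsto m(|e^\zeta|,x)$ is plurisubharmonic on $\bc\times\tilde X$.
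\item If $x\in X^*$ and $s$ is small, locally uniformly in $x$, then
$\mu_{\phi_s(x)}(A)=\mu_x(A+s)$ for every Borel set $A\subset\bc$.
\item If $\ga_x$ is holomorphic near $\{|t|\leq r\}$ and $|\ga_x|\leq M$ on this disc,
then $m(r,x)\leq\log(1+M)$.
\item If $\mu_x(\bc)\leq\la$, then $\ga_x$ is a rational map of degree at most $\la$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function in 1 is an average of the plurisubharmonic functions
$\log|F(e^{\zeta+i\theta},x)|$, minus a pluriharmonic function.

For 2, note that $\ga_{\phi_s(x)}(t)=\ga_x(t+s)$. Hence $F(t,\phi_s(x))$ and $F(t+s,x)$
are reduced representations of the same meromorphic map, and they differ by a factor
without zeros.

Under the hypothesis of 3, the dependence of solutions on initial conditions shows that
$(t,y)\mapsto\ga_y(t)$ is holomorphic near $\{|t|\leq r\}\times\{x\}$. So $F_0(\cdot,x)$
has no zeros on the disc, and $m(r,x)$ is the mean of $\frac12\log(1+|\ga_x|^2)$ on the
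circle $|t|=r$.

Finally, $\mu_x$ is the sum of $\ga_x^*\omega$ and of point masses at the zeros of
$F(\cdot,x)$. An entire curve in $\bp^N$ of area at most $\la$ is rational of degree at
most $\la$, which gives 4.
\end{proof}

\subsection{Estimates at infinity and at a nilpotent zero}
The first estimate expresses that $\xi$ is algebraic.

\begin{Lemma}
\label{Lemma:infinity}
There is $c>0$ such that, for every $x\in\tilde X$ at whose image $\xi$ does not vanish,
$$
m\Big(\frac{c\,(1+|x|)^{1-k}}{|g(x)|},\,x\Big)\leq\log(3+2|x|).
$$
\end{Lemma}

\begin{proof}
On the ball $|y|\leq2(1+|x|)$ we have $|\xi|\leq C(1+|x|)^k$ and
$\|D\xi\|\leq C(1+|x|)^{k-1}$. Put $r_x=8c(1+|x|)^{1-k}$. If $c$ is small, the solution
$y(s)$ of $\xi$ starting at $\pi(x)$ exists and stays in this ball for $|s|<r_x$. Since
$y''=D\xi(y)y'$, we may also assume that $|y'(s)-y'(0)|\leq\frac12|y'(0)|$ on this disc.
As $y'(0)\neq0$, the map $y$ is injective.

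Let $b(s)=\int_0^s d\sigma/g(y(\sigma))$. Then $\ga_x(b(s))=y(s)$ for small $s$, and for
all $|s|<r_x$ by analytic continuation. Thus $b$ is injective, and $b'(0)=1/g(x)$. By
Koebe's theorem the image of $b$ contains the disc $|t|<r_x/(4|g(x)|)$. On this disc
$|\ga_x|\leq2(1+|x|)$, and Lemma~\ref{Lemma:char}.3 applies.
\end{proof}

The second estimate says that solutions leave a nilpotent zero slowly.

\begin{Lemma}
\label{Lemma:nilpotent}
Let $p$ be a nilpotent zero. There are $c,C,\eps>0$ such that
$$
m\big(c\,|\pi(x)-p|^{-\eps},\,x\big)\leq C
$$
whenever $\pi(x)$ is close to $p$ and different from $p$.
\end{Lemma}

\begin{proof}
Embed the germ $(X,p)$ in $(\bc^e,0)$, where $e=\dim\mm/\mm^2$, and extend $\eta$ to
$(\bc^e,0)$. Its linear part is nilpotent, so in suitable linear coordinates the
equation is
$$
\dot z_i=\sum_{j>i}a_{ij}z_j+O(|z|^2),\qquad i=1,\ldots,e.
$$
For small $\delta>0$ put $z_i=\delta^{e+i}w_i$. On the polydisc $\max|w_i|\leq1$ we get
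$$
\dot w_i=\sum_{j>i}a_{ij}\delta^{j-i}w_j+O(\delta^{e+2-i})=O(\delta).
$$
Given an initial condition $z$, take $\delta=(2\max|z_i|)^{1/(2e)}$. Then
$|w_i(0)|\leq\frac12$, so the solution stays in the polydisc for $|t|\leq c'/\delta$,
with $c'$ independent of $z$. Since $|z|$ is comparable to the distance to $p$ in
$\bc^N$, Lemma~\ref{Lemma:char}.3 gives the result with $\eps=1/(2e)$.
\end{proof}

\section{An invariant plurisubharmonic function}
\label{Section:psh}

We denote by $\nu(u,x)$ the Lelong number of $u$ at $x$, normalized by
$\nu(\log|z|,0)=1$. A function is \emph{quasi-plurisubharmonic} if it is locally the sum
of a plurisubharmonic function and a smooth one. The main result of this section is the
following alternative.

\begin{Theorem}
\label{Theorem:psh}
Either all solutions of $\eta$ are rational maps of bounded degree, or there is a
plurisubharmonic function $u\not\equiv-\infty$ on $\tilde X$ such that
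\begin{enumerate}
\item $u$ is constant along the orbits of $\eta$ in $X^*$;
\item $w=u-\log|g|-\frac k2\log(1+|x|^2)$ extends to a quasi-plurisubharmonic function on
$\tilde Y$;
\item $\nu(u,\tilde p)>0$ at every point $\tilde p$ lying over a nilpotent zero of $\eta$.
\end{enumerate}
\end{Theorem}

\subsection{The Legendre transform of the characteristic}
For an integer $\la\geq1$ and $x\in\tilde X$ put
\begin{equation}
\label{eq:h}
h_\la(x)=\inf_{r>0}\Big(\frac{m(r,x)}{\la}-\log r\Big).
\end{equation}
One may think of $h_\la(x)$ as the average of $\log(1/|t|)$ over the $\la$ poles of
$\ga_x$ nearest to $t=0$, with $\mu_x$ in the role of the divisor of poles.

Kiselman's minimum principle \cite{Kiselman} states that if $v(\zeta,x)$ is
plurisubharmonic on $\bc\times U$ and independent of ${\rm Im}\,\zeta$, with $U$ a
polydisc, then $\inf_\zeta v(\zeta,x)$ is plurisubharmonic or identically $-\infty$. By
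Lemma~\ref{Lemma:char}.1 and the connectedness of $\tilde X$, each $h_\la$ is
plurisubharmonic on $\tilde X$ or identically $-\infty$. These functions are nearly
invariant when $\la$ is large.

\begin{Lemma}
\label{Lemma:almost}
Let $x\in X^*$, and let $|s|\leq1$ be as in Lemma~\ref{Lemma:char}.2. For every $R\geq1$,
$$
h_\la(x)\leq h_\la(\phi_s(x))+\frac{m(R+1,x)}{\la}+\frac1R.
$$
\end{Lemma}

\begin{proof}
Let $r>0$ and $r'=r/(1+1/R)$. For $|t|\geq R$ we have $|t-s|\leq(1+1/R)|t|$, and for
$|t|<R$ we have $|t-s|\leq R+1$. In both cases
$$
\log^+\frac{r'}{|t|}\leq\log^+\frac r{|t-s|}+\log^+\frac{R+1}{|t|}.
$$
Integrate against $\mu_x$. By (\ref{eq:jensen}) and Lemma~\ref{Lemma:char}.2,
$$
m(r',x)\leq m(r,\phi_s(x))+m(R+1,x).
$$
Since $-\log r'\leq-\log r+1/R$, we obtain
$$
h_\la(x)\leq\frac{m(r,\phi_s(x))}{\la}-\log r+\frac{m(R+1,x)}{\la}+\frac1R.
$$
Now take the infimum over $r$.
\end{proof}

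\subsection{Proof of Theorem \ref{Theorem:psh}}
Suppose first that $h_\la\equiv-\infty$ for some $\la$. If $\mu_x(\bc)>\la$ for some $x$,
then (\ref{eq:jensen}) shows that the infimum in (\ref{eq:h}) is finite at $x$. So
$\mu_x(\bc)\leq\la$ for all $x$, and the first alternative holds by
Lemma~\ref{Lemma:char}.4. It also holds if $\eta\equiv0$.

Suppose now that $\eta\not\equiv0$ and that no $h_\la$ is identically $-\infty$. Taking in
(\ref{eq:h}) the radius of Lemma~\ref{Lemma:infinity}, we find
$$
h_\la(x)\leq\log|g(x)|+k\log(1+|x|)+C.
$$
This holds outside a proper analytic subset of $\tilde X$, and hence everywhere. As
$\log|g|$ is pluriharmonic, the function
$$
w_\la=h_\la-\log|g|-\tfrac k2\log(1+|x|^2)
$$
is bounded above and satisfies $dd^cw_\la\geq-k\pi^*\omega$ on $\tilde X$. It therefore
extends to $\tilde Y$, with the same inequality.

We recall two standard facts (see \cite{GZ}). On a compact connected complex manifold, the
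quasi-plurisubharmonic functions $v$ with $\sup v=0$ and $dd^cv\geq-\theta$, for a fixed
smooth form $\theta$, form a compact subset of $L^1$. If $v_j\to v$ in this set, then
$\nu(v,x)\geq\limsup\nu(v_j,x)$ at every point $x$.

Put $c_\la=\sup w_\la$. Along a subsequence $\la\to\infty$, the functions $w_\la-c_\la$
converge in $L^1(\tilde Y)$ to a quasi-plurisubharmonic function $w$. Consequently
$h_\la-c_\la$ converges in $L^1_{\rm loc}(\tilde X)$ to a plurisubharmonic function $u$
satisfying 2.

To prove 1, fix a small open set $U$ relatively compact in $X^*$, and a small $s$. For
fixed $R$ the function $m(R+1,\cdot)$ is bounded above on $U$. Subtract $c_\la$ from both
sides in Lemma~\ref{Lemma:almost}, and let first $\la$ and then $R$ tend to infinity. This
gives $u\leq u\circ\phi_s$ almost everywhere on $U$. Both sides are plurisubharmonic, so the
inequality holds everywhere on $U$. Replacing $s$ by $-s$ gives the opposite inequality.

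To prove 3, let $z$ be local coordinates on $\tilde X$ centered at a point $\tilde p$ over a
nilpotent zero $p$. Then $|\pi(z)-p|\leq C|z|$. Taking in (\ref{eq:h}) the radius of
Lemma~\ref{Lemma:nilpotent}, we get $h_\la(z)\leq\eps\log|z|+C$ near $\tilde p$. Thus
$\nu(w_\la,\tilde p)=\nu(h_\la,\tilde p)\geq\eps$ for every $\la$, and so
$\nu(u,\tilde p)=\nu(w,\tilde p)\geq\eps$. \qed

\section{Invariant subvarieties through a nilpotent zero}
\label{Section:subvarieties}

\subsection{A maximum principle for invariant weights}
Let $\Omega$ be a holomorphic $n$-form on $\bc^N$. We write $|\Omega|^2$ for the positive
measure $i^{n^2}\Omega\wedge\overline\Omega$ on $X^*$. It is finite on bounded sets, because
analytic sets have locally finite volume. For $p\in X$ and $\rho>0$ put
$$
B_\rho=\{x\in X^*:|x-p|<\rho\},\qquad S_\rho=\{x\in X^*:\rho\leq|x-p|\leq2\rho\}.
$$

\begin{Lemma}
\label{Lemma:max}
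For every $\rho>0$ there is a constant $C$ such that
$$
\int_{B_\rho}|\eta|^2\,W\,|\Omega|^2\leq C\int_{S_\rho}W\,|\Omega|^2
$$
for every Borel function $W\colon X^*\to[0,\infty]$ which is constant along the orbits of
$\eta$.
\end{Lemma}

\begin{proof}
The functions $\min(W,j)$ are also constant along orbits. By monotone convergence we may
therefore assume that $W$ is bounded. Choose a smooth function $f\leq0$ on $\bc^N$ with
$f=|x-p|^2-4\rho^2$ for $|x-p|\leq\rho$ and $f=0$ for $|x-p|\geq2\rho$. For small $s\in\bc$,
a change of variables and the invariance of $W$ give
$$
I(s):=\int_{X^*}(f\circ\phi_{-s})\,W\,|\Omega|^2=\int_{X^*}f\,W\,|\phi_s^*\Omega|^2.
$$
At each point of $X^*$, the restriction of $\phi_s^*\Omega$ to the tangent space depends
holomorphically on $s$, so its squared modulus is subharmonic in $s$. Since $fW\leq0$, the
second expression shows that $I$ is superharmonic. The first expression shows that $I$ is
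smooth, and that
$$
0\geq\frac{\partial^2I}{\partial s\,\partial\bar s}(0)=\int_{X^*}L\,W\,|\Omega|^2,
\qquad\text{where}\quad
L=\sum_{i,j}\frac{\partial^2f}{\partial x_i\,\partial\bar x_j}\,\eta_i\bar\eta_j.
$$
The function $L$ equals $|\eta|^2$ on $B_\rho$, is bounded on $S_\rho$ and vanishes elsewhere.
The inequality follows.
\end{proof}

\subsection{Lowering the dimension}
We need two classical results on Lelong numbers. By Skoda's theorem \cite{Skoda}, if $v$ is
plurisubharmonic and $\nu(v,x)<1$, then $e^{-2v}$ is integrable near $x$. By Siu's theorem
\cite{Siu}, if $v$ is quasi-plurisubharmonic on a complex manifold and $a>0$, then
$\{x:\nu(v,x)\geq a\}$ is a proper closed analytic subset.

\begin{Proposition}
\label{Proposition:step}
Suppose that $n\geq2$, that $\eta\not\equiv0$, and that $p$ is a nilpotent zero. Then there is
an irreducible invariant algebraic subvariety $Z\subset X$ with $p\in Z$ and $0<\dim Z<n$.
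\end{Proposition}

\begin{proof}
We treat separately the two alternatives of Theorem~\ref{Theorem:psh}.

\medskip\noindent{\bf Case 1}: the solutions are rational of bounded degree.
Take points $x_j\to p$ of $X$ at which $\eta$ does not vanish. The curves
$C_j=\ga_{x_j}(\bp^1)\subset Y$ have bounded degree, and each $C_j\cap X$ is invariant. By the
compactness of the Chow variety, a subsequence converges in the Hausdorff metric to an algebraic
curve $C_\infty\subset Y$, and $p\in C_\infty$. If $y_j\in C_j$ tends to $y\in C_\infty\cap X$,
then $\phi_s(y_j)\in C_j$ for all $s$ in a fixed small disc, and so $\phi_s(y)\in C_\infty$. Thus
$C_\infty\cap X$ is invariant, and we take for $Z$ one of its components through $p$.

\medskip\noindent{\bf Case 2}: there is a function $u$ as in Theorem~\ref{Theorem:psh}.
Choose a form $\Omega=dx_{i_1}\wedge\cdots\wedge dx_{i_n}$ that does not vanish identically on
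$X^*$, a component $\eta_i$ of $\eta$ that does not vanish identically on $X$, and a point
$\tilde p$ over $p$. In coordinates $z$ centered at $\tilde p$ we have
$$
\pi^*(\eta_i\Omega)=G(z)\,dz_1\wedge\cdots\wedge dz_n,\qquad u(z)\leq\eps\log|z|+C,
$$
where $G\not\equiv0$ is holomorphic and $\eps=\nu(u,\tilde p)>0$. Fix $A>0$ with
$A\eps\geq n+{\rm ord}_0G$. Then $|G|^2e^{-2Au}$ is not integrable on any neighborhood of
$\tilde p$. Hence
$$
\int_{B_\rho}|\eta|^2e^{-2Au}|\Omega|^2=\infty\qquad\text{for every }\rho>0.
$$
By Lemma~\ref{Lemma:max} with $W=e^{-2Au}$, the integral of $e^{-2Au}|\Omega|^2$ over $S_\rho$
is infinite as well. The set of points of $\tilde X$ lying over $\{\rho\leq|x-p|\leq2\rho\}$ is
compact. By Skoda's theorem it must contain a point at which the Lelong number of $u$ is at least
$1/A$.

Let $E=\{x\in\tilde Y:\nu(w,x)\geq1/A\}$, with $w$ as in Theorem~\ref{Theorem:psh}. By the theorems
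of Siu and Chow, $E$ is a proper algebraic subset of $\tilde Y$. On $\tilde X$ the functions $u$
and $w$ have the same Lelong numbers. Therefore the algebraic set $\pi(E)\cap X$, whose dimension
is less than $n$, meets $\{\rho\leq|x-p|\leq2\rho\}$ for every $\rho>0$. So it has an irreducible
component $Z_0$ of positive dimension through $p$.

If $Z_0$ is contained in the singular set of $X$, let $Z$ be a component of the singular set
containing $Z_0$; it is invariant. Otherwise $Z_0\cap X^*$ is an irreducible component of
$$
\{x\in X^*:\nu(u,x)\geq1/A\}.
$$
The local flow preserves $u$, and hence this set. Thus $\eta$ is tangent to each of its components,
and we take $Z=Z_0$.
\end{proof}

\section{Flows on curves}
\label{Section:curves}

The induction starts from the following elementary case.

\begin{Lemma}
\label{Lemma:curve}
Suppose that $n=1$, that $\eta\not\equiv0$, and that $p$ is a nilpotent zero. Then $X$ is
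parametrized by a rational solution $\ga$ of $\eta$ with $\lim_{t\to\infty}\ga(t)=p$.
\end{Lemma}

\begin{proof}
Here $\tilde Y$ is a compact Riemann surface. Let $X^0\subset X^*$ be the set where $\eta\neq0$; its
complement in $\tilde Y$ is finite. The solution through a point of $X^0$ extends to a non-constant
holomorphic map $\ga\colon\bc\to\tilde Y$. If $\ga(t_1)=\ga(t_2)\in X^0$, then $t_1-t_2$ is a period of
$\ga$, by the uniqueness of solutions. Let $\Lambda$ be the discrete group of periods. The induced map
$\bc/\Lambda\to\tilde Y$ is open, and injective outside a discrete set, so it is injective. By Picard's
theorem it has no essential singularity at a puncture. It therefore extends to an isomorphism from the
compactification of $\bc/\Lambda$ onto $\tilde Y$, which carries $\partial/\partial t$ to $\eta$. Thus
$\eta$ is holomorphic on $\tilde Y$. According as $\Lambda$ has rank $2$, $1$ or $0$, it has no zero, two
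simple zeros, or a single double zero at $t=\infty$.

Let $\tilde p\in\tilde Y$ lie over $p$, and choose $f\in\mm$ whose order $a\geq1$ at $\tilde p$ is as
small as possible. If $\eta(\tilde p)\neq0$, then $\eta f\in\mm$ has order $a-1$, which is impossible. If
$\tilde p$ is a simple zero, then $\eta^jf$ has order $a$ for every $j$. This is impossible too, because
$\eta^jf\in\mm^2$ for large $j$. Hence $\tilde p$ is a double zero. So $\Lambda=0$ and
$\tilde p=\ga(\infty)$, and $\pi\circ\ga$ is the required solution.
\end{proof}

\section{Proof of the main theorems}
\label{Section:proofs}

\begin{proof}[Proof of Theorem \ref{Theorem:main}]
We replace $X$ by an affine neighborhood of $p$ as in \S\ref{Section:growth}; at the end we take the
closure of the curve obtained. We argue by induction on $n=\dim X$. If $\eta\equiv0$, any irreducible
algebraic curve through $p$ will do. Suppose that $\eta\not\equiv0$. For $n=1$ the theorem is
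Lemma~\ref{Lemma:curve}.

For $n\geq2$, let $Z$ be the subvariety given by Proposition~\ref{Proposition:step}. The restriction of
$\eta$ to $Z$ is of algebraic type, and it has meromorphic solutions because these are solutions of
$\eta$. The cotangent space of $Z$ at $p$ is a quotient of $\mm/\mm^2$, so $p$ is a nilpotent zero of the
restriction. The induction hypothesis applied to $Z$ gives the curve $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary:ghys}]
Suppose first that $p$ is nilpotent. Since $p$ is isolated, Theorem~\ref{Theorem:main} gives a
non-constant rational solution $\ga$ tending to $p$, and its image is a separatrix. Choose $f\in\mm$ such
that the order $a\geq1$ of $f\circ\ga$ at $t=\infty$ is as small as possible. Then
$(\eta f)\circ\ga=(f\circ\ga)'$ has order $a+1$, while every element of $\mm^3$ has order at least $3a$
along $\ga$. As $a+1<3a$, we have $\eta f\notin\mm^3$.

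If $p$ is not nilpotent, the linear part of $\eta$ is already non-zero. When $X$ is smooth at $p$, take an
eigenvalue $\alpha$ of maximal modulus. No multiple $j\alpha$ with $j\geq2$ is an eigenvalue. By the
classical theorem of Briot and Bouquet, the equation $\alpha s\,x'(s)=\eta(x(s))$ then has a convergent
solution with $x(0)=p$ and $x'(0)$ an eigenvector for $\alpha$. Its image is a separatrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:stein}]
Suppose that the isolated zero $p$ is nilpotent, and let $\ga$ be the solution given by
Theorem~\ref{Theorem:main}. By completeness $\ga(\bc)\subset X$. Since $\ga(t)\to p$ as $t\to\infty$, we
obtain a non-constant holomorphic map $\bp^1\to X$. This is impossible in a Stein space, so $\eta$ has a
non-zero eigenvalue at $p$.

Let $\Gamma\subset\bc$ be the additive group generated by the eigenvalues of $\eta$ on $\mm/\mm^2$. It is
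a non-zero free abelian group of finite rank. The generalized eigenspaces of the derivation $\eta$ define
a $\Gamma$-grading of each algebra $\O_{X,p}/\mm^j$. These gradings are preserved by $\eta$ and are
compatible as $j$ varies. A non-zero homomorphism $\Gamma\to\mathbb Z$ turns them into compatible
$\mathbb Z$-gradings, which are non-trivial on $\mm/\mm^2$. These define the required $\bc^*$-action on
$\widehat\O_{X,p}$.
\end{proof}

\begin{Remark}
The statements are sharp. The vector field $\sum_{i=1}^n x_i^2\,\partial/\partial x_i$ has rational
solutions and an isolated zero with vanishing linear part, and it is complete on $(\bp^1)^n$. So the
second jet cannot be replaced by the first in Corollary~\ref{Corollary:ghys}, and the Stein hypothesis is
needed in Theorem~\ref{Theorem:stein}. The complete vector fields $x_1^j\,\partial/\partial x_2$ show that
non-isolated zeros can have any order. The Weierstrass system $\dot x=y$, $\dot y=6x^2$ illustrates the
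second alternative of Theorem~\ref{Theorem:main} with transcendental general solution: the origin is an
isolated nilpotent zero, and the rational solution is $x=t^{-2}$.
\end{Remark}

\begin{Remark}
\label{Remark:limits}
Algebraicity enters mainly through Lemma~\ref{Lemma:infinity}. That lemma bounds the mass of $dd^ch_\la$
independently of $\la$, so that the poles survive in the limit, and it makes the subvariety $Z$ algebraic.
Some hypothesis of this kind is needed in Theorem~\ref{Theorem:main}: singular surfaces obtained from Kato
surfaces carry complete vector fields with no separatrix through the singular point \cite{Guillot}. We do
not know whether Theorem~\ref{Theorem:stein} holds for every complete holomorphic vector field on a Stein
space. We also do not know whether Corollary~\ref{Corollary:ghys} holds for algebraic vector fields whose
solutions are single-valued but have natural boundaries.
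\end{Remark}

\begin{thebibliography}{99}

\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{On fixed point schemes of actions of multiplicative and
additive groups}, Topology 12 (1973), 99--103.

\bibitem{Bombieri} E. Bombieri, \emph{Algebraic values of meromorphic maps}, Invent. Math. 10 (1970),
267--287.

\bibitem{Brunella} M. Brunella, \emph{Uniformisation of foliations by curves}, in: Holomorphic Dynamical
Systems, Lecture Notes in Math. 1998, Springer, 2010, 105--163.

\bibitem{CMS} C. Camacho, H. Movasati and B. Sc\'ardua, \emph{$\bc^*$-actions on Stein analytic spaces
with isolated singularities}, arXiv preprint, September 2007.

\bibitem{CS} C. Camacho and P. Sad, \emph{Invariant varieties through singularities of holomorphic vector
fields}, Ann. of Math. 115 (1982), 579--595.

\bibitem{GR} \'E. Ghys and J. C. Rebelo, \emph{Singularit\'es des flots holomorphes II}, Ann. Inst. Fourier
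47 (1997), 1117--1174.

\bibitem{GL} X. G\'omez-Mont and I. Luengo, \emph{Germs of holomorphic vector fields in $\bc^3$ without a
separatrix}, Invent. Math. 109 (1992), 211--219.

\bibitem{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge--Amp\`ere Equations}, EMS Tracts in
Mathematics 26, 2017.

\bibitem{Guillot} A. Guillot, \emph{Vector fields, separatrices and Kato surfaces}, Ann. Inst. Fourier 64
(2014), 1331--1361.

\bibitem{Kiselman} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic
functions}, Invent. Math. 49 (1978), 137--148.

\bibitem{LG} P. Lelong and L. Gruman, \emph{Entire Functions of Several Complex Variables}, Springer, 1986.

\bibitem{OW} P. Orlik and P. Wagreich, \emph{Isolated singularities of algebraic surfaces with $\bc^*$
action}, Ann. of Math. 93 (1971), 205--228.

\bibitem{Rebelo} J. C. Rebelo, \emph{Singularit\'es des flots holomorphes}, Ann. Inst. Fourier 46 (1996),
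411--428.

\bibitem{RR} J. C. Rebelo and H. Reis, \emph{On the resolution of singularities of one-dimensional
foliations on three-manifolds}, Russian Math. Surveys 76 (2021), 291--355.

\bibitem{Rothstein} W. Rothstein, \emph{Ein neuer Beweis des Hartogsschen Hauptsatzes und seine Ausdehnung
auf meromorphe Funktionen}, Math. Z. 53 (1950), 84--95.

\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed
positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem{Skoda} H. Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini dans $\bc^n$}, Bull. Soc.
Math. France 100 (1972), 353--408.

\bibitem{Suzuki} M. Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif complexe sur l'espace
de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 517--546.

\end{thebibliography}

\end{document}
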